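\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trace}{trace}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
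\newcommand{\Wbar}{\overline{W}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\res}[1]{\langle #1 \rangle}

\begin{document}

\title{Reduction modulo $p$ of the coarse moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_g$ be the coarse moduli space of smooth curves of genus $g$ over the integers. We show that its formation does not commute with reduction modulo $p$: if $p \ge 13$ and $g \ge p(p-1)/2$, then $M_g \otimes \FF_p$ is not normal, and hence is not the coarse moduli space of curves in characteristic $p$. The smallest example that we obtain has $g = 18$ and $p = 13$. For principally polarised abelian varieties, we show that base change holds over the ordinary locus in every characteristic, and that it fails in characteristic three for $g = 5$ and all $g \ge 7$. The proofs compare deformation rings with permutation representations, by means of a local form of Molien's formula.
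\end{abstract}

\maketitle

\section{Introduction}

Let $\cM_g$ be the stack of smooth projective curves of genus $g \ge 3$ over $\ZZ$, and $M_g$ its coarse moduli space. Given a prime $p$, there are two candidates for the moduli space of curves in characteristic $p$: the fibre $M_g \otimes \FF_p$, and the coarse space $M_{g,p}$ of the stack $\cM_g \otimes \FF_p$. They are related by a universal homeomorphism
\[
	\varphi_p \colon M_{g,p} \longrightarrow M_g \otimes \FF_p .
\]
The question that we address is whether $\varphi_p$ is always an isomorphism, or equivalently, whether the fibres of $M_g$ over $\ZZ$ are normal; see \cite{Benoist}. The same question arises for the coarse space $A_g$ of the stack $\cA_g$ of principally polarised abelian varieties.

If $p > 2g+1$, then no automorphism group has order divisible by $p$, and $\varphi_p$ is an isomorphism by tameness \cite{AOV}. For elliptic curves, base change holds at every prime \cite[\S3.3]{Cesnavicius:X0}. On the other hand, \v{C}esnavi\v{c}ius \cite{Cesnavicius:fails} showed that it fails at $p=2$ for certain modular curves with level structure, and Bertin and M\'ezard \cite{BM:quotients} studied the corresponding problem for quotients of curves by wild group actions. We know of no earlier instance of failure for $M_g$ or $A_g$. Our results are the following.

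\begin{thm*}
For the moduli space of curves:
\begin{enumerate}[label=(\arabic*)]
	\item if $p \ge 13$ and $g \ge p(p-1)/2$, then $M_g \otimes \FF_p$ is not normal, and $\varphi_p$ is not an isomorphism;
	\item for every $g \ge 54$, some fibre of $M_g \to \Spec \ZZ$ is not normal;
	\item $M_{18} \otimes \FF_{13}$ is not normal at the point given by the curve $y^{13} - y = x^2 + x + 1/x$.
\end{enumerate}
For the moduli space of principally polarised abelian varieties:
\begin{enumerate}[label=(\arabic*), resume]
	\item for every $p$, the map $\varphi_p$ is an isomorphism over the ordinary locus;
	\item if $g = 5$ or $g \ge 7$, then $A_g \otimes \FF_3$ is not normal, and $\varphi_3$ is not an isomorphism.
\end{enumerate}
\end{thm*}

Statements (1)--(3) are Corollary~\ref{cor:Mg}, which is deduced from the more precise Theorem~\ref{thm:Mg}. Statement (4) is Theorem~\ref{thm:ordinary}, and (5) is Theorem~\ref{thm:Ag}. We do not decide whether base change holds for $M_g$ when $p \le 11$; see Remark~\ref{rem:thirteen}.

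Locally, the question asks whether the invariants of a finite group acting on a deformation ring commute with reduction modulo $p$. Our starting point is the idea underlying Maithani's work on permutation groups \cite{Maithani}: when a group permutes a basis of monomials, orbit sums describe the invariants over every coefficient ring, and so quantities in characteristic $p$ can be computed in characteristic zero by Molien's formula. Applied to Serre--Tate coordinates, this gives (4) at once.

For the other statements, we use the idea in reverse. Let $C = \langle \sigma \rangle$ have order $p$. A $\ZZ_p[C]$-lattice is a direct sum of copies of $\ZZ_p$, $\ZZ_p[C]$, and $\ZZ_p[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. Its invariants commute with reduction modulo $p$ exactly when the last summand is absent, i.e., when it is a permutation representation. In that case, the trace of $\sigma$ counts the fixed basis vectors. Thus, if base change holds for a local ring, then the ``trace of $\sigma$'' should be positive, since the monomial $1$ is fixed. In Section~\ref{sec:molien} we make sense of this trace, and express it as a sum of Molien terms $1/\det(1-\sigma)$ over the lifts of the action to characteristic zero. For an Artin--Schreier curve with a fixed point of conductor two, the sum has a factor indexed by the quotients of the Fermat curve of degree $p$. In Section~\ref{sec:sum} we evaluate this factor using Sali\'e sums, and find that it vanishes as soon as $p \ge 13$.

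The formula of Section~\ref{sec:molien} is a local, mixed characteristic version of the holomorphic Lefschetz formula \cite{AtiyahBott}, and the use of a Koszul complex in its proof is borrowed from the $K$-theoretic treatment of that formula \cite{Thomason}. The main external input is the local-global principle of Bertin and M\'ezard \cite{BM:deformations}.

\section{Preliminaries}

Throughout, $k$ is an algebraic closure of $\FF_p$, and $W$ is its ring of Witt vectors. We write $\Kbar$ for an algebraic closure of $W[1/p]$, and $\Wbar$ for the integral closure of $W$ in $\Kbar$. We fix a primitive $p$-th root of unity $\zeta \in \Wbar$; exponents of $\zeta$, including fractions, are read in $\FF_p$. The trace from $\QQ(\zeta)$ to $\QQ$ is denoted by $\T$. For $a \in \FF_p^\times$, we let $\res{a}$ be its representative in $\{1, \ldots, p-1\}$. Lastly, $C = \langle \sigma \rangle$ is a group of order $p$, and $q \coloneqq (p-1)/2$ when $p$ is odd.

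\subsection{Local rings of coarse spaces}

Let $\cM$ be $\cM_g$ or $\cA_g$, with $g \ge 3$, and let $M$ be its coarse space. Fix $x \in \cM(k)$. Its automorphism group $\Gamma$ acts on its universal deformation ring $S \cong W[\![t_1, \ldots, t_N]\!]$. After extending scalars to $k$, the map induced by $\varphi_p$ on completed local rings at $x$ is the first map in the exact sequence
\begin{equation} \label{eq:basechange}
	0 \longrightarrow S^\Gamma/pS^\Gamma \longrightarrow (S/pS)^\Gamma \longrightarrow H^1(\Gamma, S)[p] \longrightarrow 0;
\end{equation}
see \cite[I.8.2.1]{DeligneRapoport}.

\begin{lem} \label{lem:criterion}
The map $\varphi_p$ is an isomorphism at $x$ if and only if $H^1(\Gamma, S) = 0$. If $p$ is odd and $H^1(\Gamma, S) \ne 0$, then $M \otimes \FF_p$ is not normal at $x$.
\end{lem}
\begin{proof}
A power of $p$ kills $H^1(\Gamma, S)$, so the first statement follows from \eqref{eq:basechange}. The generic automorphism group of $\cM \otimes k$ is trivial for curves, and is $\{\pm 1\}$ for abelian varieties. Thus, for odd $p$, the kernel of the action of $\Gamma$ on $S/pS$ has order prime to $p$, and there is a nonzero transfer $b = \Tr_\Gamma(a) \in S/pS$. For any $f \in (S/pS)^\Gamma$, the element $bf = \Tr_\Gamma(af)$ lifts to $S^\Gamma$, as does $b$. Hence the inclusion in \eqref{eq:basechange} is a finite birational extension of domains. If it is strict, then the smaller ring is not normal. Normality is unaffected by extending scalars to $k$ and completing.
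\end{proof}

\begin{lem} \label{lem:sylow}
Let $p$ be odd, and $C \le \Gamma$. Suppose that the normaliser of $C$ in $\Gamma$ is $C$, or that $\cM = \cA_g$ and the normaliser is $C \times \{\pm 1\}$. Then $H^1(\Gamma, S) \cong H^1(C, S)$.
\end{lem}
\begin{proof}
The hypothesis makes $C$ a Sylow subgroup, and distinct conjugates of $C$ meet trivially. By the theorem on stable elements \cite[III.10.3]{Brown}, $H^1(\Gamma, S)$ is the part of $H^1(C, S)$ fixed by the normaliser. The element $-1$ is central and acts trivially on $S$.
\end{proof}

\subsection{Curves with an automorphism of order $p$}

By a \emph{$C$-curve} we mean a smooth projective connected curve $X$ over an algebraically closed field, with a faithful action of $C$. We write $g$ for the genus of $X$, and $h$ for that of $X/C$. If $d$ is the degree of the fixed scheme of $\sigma$, then the Riemann--Hurwitz formula reads
\begin{equation} \label{eq:RH}
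	g = ph + (p-1)(d-2)/2.
\end{equation}

In characteristic $p$, a fixed point has \emph{conductor} $m$ if the fixed scheme has length $m+1$ there. This means that the cover is given locally by $y^p - y = f$, where $f$ has a pole of order $m$ prime to $p$. Since $f$ is then an $m$-th power in the completed local field, the local action is isomorphic to that of $\sigma^* y = y+1$ at the point at infinity of $y^p - y = x^m$.

Over $\Kbar$, the fixed scheme is reduced. We say that a fixed point has \emph{exponent} $a \in \FF_p^\times$ if $\sigma^*$ acts on its cotangent line by $\zeta^{1/a}$. Let $a_1, \ldots, a_d$ be the exponents, and assume that $g \ge 2$. For $j \in \FF_p^\times$, the Chevalley--Weil formula gives the multiplicity of the eigenvalue $\zeta^j$ as
\begin{align}
	h - 1 + \sum_{i} \Big(1 - \frac{\res{j a_i}}{p}\Big) \quad &\text{on } H^0(X, \omega_X), \label{eq:CW1} \\
	3h - 3 + \sum_{i} \nu(j a_i) \quad &\text{on } H^0(X, \omega_X^{2}), \label{eq:CW2}
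\end{align}
where
\[
	\nu(a) \coloneqq 2 - \frac{\res{a}}{p} - \delta_{a,1}.
\]
Indeed, let $w_i$ be the least integer with $w_i \ge n$ and $w_i \equiv j a_i \pmod p$. The $\zeta^j$-eigensheaf of $\omega_X^n$ is a line bundle on $X/C$ of degree $n(2h-2) + \sum_i (n - w_i/p)$, and its $H^1$ vanishes. Note that the integrality of \eqref{eq:CW1} forces $\sum_i a_i = 0$.

\subsection{Equivariant deformations} \label{sec:deformations}

Let $X$ be a $C$-curve over $k$ of genus at least two, with fixed points $P_0, \ldots, P_r$ of conductors $m_0, \ldots, m_r$. Let $S$ be the universal deformation ring of $X$, and $I$ the ideal generated by all $\sigma(s) - s$. Then $S/I$ is the universal deformation ring of the pair $(X, \sigma)$. Let $R_m$ denote the versal deformation ring, over $W$, of the action of $C$ on $k[\![z]\!]$ with conductor $m$.

\begin{thm}[{Bertin--M\'ezard \cite[3.3.4, 3.3.5]{BM:deformations}}] \label{thm:BM}
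There is an isomorphism
\[
	S/I \cong \big(R_{m_0} \mathbin{\widehat{\otimes}}_W \cdots \mathbin{\widehat{\otimes}}_W R_{m_r}\big)[\![u_1, \ldots, u_n]\!]
\]
for some $n \ge 0$, under which the universal deformation of $(X, \sigma)$ induces at $P_i$ the local deformation pulled back from the $i$-th factor.
\end{thm}

A local $W$-homomorphism $s \colon R_m \to \Wbar$ gives an action of $C$ on a formal disc in characteristic zero. This action has $m+1$ fixed points, namely the zeros of $\sigma^* z - z$. We call the multiset of their exponents the \emph{type} of $s$. The exponents of a lift of $(X,\sigma)$ to $\Wbar$ are obtained by putting together the types of its local deformations.

\section{Permutation representations and the ordinary locus}

If a finite group $\Gamma$ acts on a finite set $\Omega$, then the orbit sums form a basis for the invariants of both $W[\Omega]$ and $k[\Omega]$. Thus, invariants commute with reduction modulo $p$, and $H^1(\Gamma, W[\Omega]) = 0$. This is the observation exploited in \cite{Maithani}, and it has the following consequence.

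\begin{thm} \label{thm:ordinary}
For $\cA_g$, the map $\varphi_p$ is an isomorphism at every ordinary point.
\end{thm}
\begin{proof}
Let $(A, \theta)$ be ordinary over $k$, and set $L \coloneqq \Sym^2 T_p A(k)$. By Serre--Tate theory \cite[Theorem 2.1]{Katz}, the deformation space of $(A, \theta)$ is $\Hom(L, \widehat{\mathbb{G}}_m)$, functorially in $(A, \theta)$. Therefore, $S = \varprojlim_n W[L/p^n L]$, and $\Gamma$ acts by permuting the finite sets $L/p^n L$. Inverse limits are exact on systems of finitely generated $W$-modules, so
\[
	H^1(\Gamma, S) = \varprojlim\nolimits_n H^1(\Gamma, W[L/p^n L]) = 0 .
\]
The result follows from Lemma~\ref{lem:criterion}.
\end{proof}

\section{A local Molien formula} \label{sec:molien}

In this section, $V \subset \Wbar$ is a finite extension of $W$ that is a discrete valuation ring containing $\zeta$, and $C$ acts on $S \coloneqq V[\![t_1, \ldots, t_N]\!]$ by $V$-algebra automorphisms. As before, $I$ is the ideal generated by all $\sigma(s) - s$; it is generated by the elements $\sigma(t_i) - t_i$.

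We call a minimal prime $\fz$ of $I$ \emph{horizontal} if $p \notin \fz$. For such a prime, $S_\fz$ is a regular local ring containing $\QQ(\zeta)$, and $\sigma$ acts trivially on its residue field $\kappa(\fz)$. Choose a regular system of parameters consisting of eigenvectors. The ideal $I S_\fz$ is generated by those whose eigenvalue is not $1$. As $\fz$ is minimal over $I$, it follows that $I S_\fz = \fz S_\fz$, and that $1$ is not an eigenvalue on $N_\fz \coloneqq \fz S_\fz / \fz^2 S_\fz$. We may thus define the \emph{Molien term}
\[
	\mu(\fz) \coloneqq \frac{1}{\det(1 - \sigma \mid N_\fz)} \in \QQ(\zeta).
\]

Now fix a minimal prime $\fp$ of $(I, p)$. It is $C$-stable, so $A \coloneqq S_\fp$ is finite over the local ring $R \coloneqq A^C = (S^C)_{\fp \cap S^C}$. Let $\delta$ be the degree of the extension of their residue fields. For a horizontal prime $\fz \subset \fp$, set
\[
	e(\fz) \coloneqq \ell_A\big(A/(\fz, p)A\big).
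\]

By an \emph{equivariant module} we mean a finitely generated $A$-module $M$ with a compatible action of $C$. Its Tate cohomology modules are
\[
	\Hh^0(M) = M^C/\Tr_C(M) \quad\text{and}\quad \Hh^1(M) = H^1(C, M) = \ker(\Tr_C)/(\sigma - 1)M .
\]
Both are finitely generated $R$-modules killed by $\Tr_C(A)$. We claim that they have finite length. Suppose that a prime $\fq$ of $A$ contains $\Tr_C(A)$. It contains $p = \Tr_C(1)$. It also contains $I$, for otherwise the $p$ homomorphisms $A \to \kappa(\fq)$ induced by the elements of $C$ would be distinct, and their sum would be nonzero by the independence of characters. Hence $\fq = \fp A$, proving the claim. We may therefore define
\[
	\eta(M) \coloneqq \ell_R \Hh^0(M) - \ell_R \Hh^1(M).
\]
As with the Herbrand quotient, $\eta$ is additive on short exact sequences, and vanishes on modules of finite length.

\begin{thm} \label{thm:molien}
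With the above notation, we have
\[
	\eta(A) = \frac{\delta}{p-1} \sum_{\fz \subset \fp} e(\fz)\, \T(\mu(\fz)),
\]
where $\fz$ runs over the horizontal primes contained in $\fp$.
\end{thm}

The proof uses two computations of $\eta$.

\begin{lem} \label{lem:lattice}
If $\Lambda$ is a $\ZZ[C]$-lattice, then $\eta(A \otimes_\ZZ \Lambda) = \trace(\sigma \mid \Lambda)\, \eta(A)$.
\end{lem}
\begin{proof}
If $F$ is a finite $C$-module, then $A \otimes F$ has a filtration with quotients $A/pA$, and $\eta(A/pA) = \eta(A) - \eta(A) = 0$. Hence $\eta(A \otimes \Lambda)$ depends only on $\Lambda \otimes \QQ$, and does so additively. The Grothendieck group of $\QQ[C]$ is generated by $\QQ$ and $\QQ[C]$. The statement is clear for $\Lambda = \ZZ$, and both sides vanish for $\Lambda = \ZZ[C]$.
\end{proof}

Let $M$ be an equivariant module killed by a power of $I$, and $\fz \subset \fp$ a horizontal prime. Then $M_\fz$ has a finite equivariant filtration whose quotients are copies of $\kappa(\fz)$, with $\sigma$ acting on each by a power of $\zeta$. Let $t_\fz(M) \in \ZZ[\zeta]$ be the sum of these powers. This is additive in $M$.

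\begin{lem} \label{lem:supported}
For such a module, $\eta(M) = \frac{\delta}{p-1} \sum_{\fz \subset \fp} e(\fz)\, \T(t_\fz(M))$.
\end{lem}
\begin{proof}
By additivity, we may assume that $IM = 0$, so that $M$ is a module over the commutative ring $(A/IA)[C]$. By additivity again, we may take $M$ to be the quotient of this ring by a prime ideal. If the prime contains $p$, then $M$ has finite length, and both sides vanish. Otherwise, since $\dim A/IA \le 1$, we have $M = A/\fz A$ for a horizontal $\fz$, with $\sigma$ acting by some $\zeta^j$.

If $j = 0$, then $\Hh^0(M) = M/pM$ and $\Hh^1(M) = 0$, so $\eta(M) = \delta e(\fz)$. If $j \ne 0$, then $\Hh^0(M) = 0$ and $\Hh^1(M) = M/(\zeta^j - 1)M$, so $\eta(M) = -\delta e(\fz)/(p-1)$. These agree with $\T(1) = p-1$ and $\T(\zeta^j) = -1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:molien}]
Let $J$ be the augmentation ideal of $\ZZ[C]$, and set $\Lambda \coloneqq J^{\oplus N}$. Then $\det(1 - \sigma \mid \Lambda) = p^N$. The map $\Lambda \to A$ given by $(\alpha_i) \mapsto \sum_i \alpha_i(t_i)$ is equivariant, and its image generates $IA$. Let $K_\bullet = A \otimes \bigwedge^\bullet \Lambda$ be the associated Koszul complex. Its homology is killed by $I$, and Lemma~\ref{lem:lattice} gives
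\[
	\sum_i (-1)^i \eta(H_i(K_\bullet)) = \sum_i (-1)^i \eta(K_i) = p^N \eta(A).
\]

Let $\fz \subset \fp$ be horizontal. Since $I A_\fz = \fz A_\fz$, any eigenbasis of $\Lambda \otimes \QQ(\zeta)$ has a subset that maps to a regular system of parameters of $A_\fz$. Let $E$ be the span of the remaining eigenvectors. Splitting the Koszul complex accordingly shows that $H_i(K_\bullet)_\fz \cong \kappa(\fz) \otimes \bigwedge^i E$ equivariantly. Thus,
\[
	\sum_i (-1)^i t_\fz(H_i(K_\bullet)) = \det(1 - \sigma \mid E) = p^N \mu(\fz).
\]
Now apply Lemma~\ref{lem:supported} to the modules $H_i(K_\bullet)$, and divide by $p^N$.
\end{proof}

\begin{cor} \label{cor:obstruction}
If $\sum_{\fz \subset \fp} e(\fz)\, \T(\mu(\fz)) \le 0$ for some minimal prime $\fp$ of $(I,p)$, then $H^1(C, S) \ne 0$.
\end{cor}
\begin{proof}
We have $\Tr_C(a) \equiv pa \pmod{IA}$, so $1 \notin \Tr_C(A)$, and $\Hh^0(A) \neq 0$. As $\eta(A) \le 0$, it follows that $H^1(C, A) \ne 0$. This module is a localisation of $H^1(C, S)$.
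\end{proof}

\begin{rem} \label{rem:KS}
We shall apply this to a universal deformation ring with scalars extended from $W$ to $V$; the extension does not affect the vanishing of $H^1$. The Molien terms are then computed as follows. Given a horizontal prime $\fz$, choose a local $V$-homomorphism $y \colon S/\fz \to \Wbar$. It defines a $C$-curve $X_y$, or a principally polarised abelian variety $A_y$ with an action of $C$, over $\Kbar$. By the Kodaira--Spencer isomorphism, the cotangent space of $\Spec S[1/p]$ at $y$ is
\[
	T_y^* = H^0(X_y, \omega^2) \quad\text{or}\quad T_y^* = \Sym^2 H^0(A_y, \Omega^1).
\]
In characteristic zero, the action is formally linearisable at $y$. Hence the eigenvalues on $N_\fz$ are the eigenvalues on $T_y^*$ other than $1$, with the same multiplicities, and $\dim S/\fz = 1 + \dim (T_y^*)^C$. Replacing $\sigma$ by $\sigma^{-1}$ does not change $\T(\mu(\fz))$, so the choice between left and right actions is immaterial.
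\end{rem}

\section{Artin--Schreier curves}

In this section, $p$ is odd. We first construct curves to which Lemma~\ref{lem:sylow} applies.

\begin{lem} \label{lem:existence}
Let $h, r \ge 0$ with $(h, r) \ne (0,0)$. Let $m_0 = 2$, $m_1 \in \{1, 2\}$, and $m_i = 1$ for $i \ge 2$. There is a $C$-curve $X$ over $k$ such that $X/C$ has genus $h$, the conductors are $m_0, \ldots, m_r$, and $C$ is its own normaliser in $\Aut(X)$.
\end{lem}
\begin{proof}
Choose a curve $Y$ of genus $h$ and a set $B = \{Q_0, \ldots, Q_r\}$ of points such that the group $G_0$ of automorphisms fixing $Q_0$ and preserving $B$ acts faithfully on the tangent line at $Q_0$. This is possible in each genus:
\begin{itemize}
	\item if $h \ge 2$, take $Q_0$ to be fixed by no nontrivial automorphism;
	\item if $h = 1$, take $Y$ with $\Aut(Y, Q_0) = \{\pm 1\}$;
	\item if $h = 0$, take $Q_0 = \infty$, and $Q_1, \ldots, Q_r \in k$ linearly independent over $\FF_p$, so that no nontrivial translation preserves $B$.
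\end{itemize}
The group $G_0$ is abelian. It is finite unless $(h, r) = (0,1)$, in which case it is $k^\times$.

Let $U_i$ be the space of polar parts of order at most $m_i$ at $Q_i$. Each $\alpha \ne 1$ in $G_0$ acts on $U_0$ with distinct eigenvalues of the form $\theta$ and $\theta^2$. Hence $U_0$ has a basis of common eigenvectors, with poles of orders one and two. Let $\xi_0$ be their sum. No $\alpha \ne 1$ in $G_0$ maps $\xi_0$ to a multiple of itself. For $i \ge 1$, choose $\xi_i \in U_i$ of order exactly $m_i$. If $r \ge 1$ and $m_1 = 2$, we further require that $\alpha^* \xi_0 \notin \FF_p^\times \xi_1$ for every automorphism $\alpha$ of $(Y, B)$ with $\alpha(Q_1) = Q_0$. Such automorphisms form at most one coset of $G_0$, so this excludes a subset of dimension at most one in the plane $U_1$.

The $\xi_i$ define a class in $H^1(Y, \cO_Y)$, and Frobenius minus the identity is surjective on this group. Hence there is $f \in k(Y)$ that is locally Artin--Schreier equivalent to $\xi_i$ at $Q_i$, and to $0$ at all other points. Let $X$ be the cover $y^p - y = f$; it has the required conductors.

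An automorphism of $X$ normalising $C$ induces an automorphism $\alpha$ of $Y$ such that $\alpha^* f$ is Artin--Schreier equivalent to $af$, for some $a \in \FF_p^\times$. Distinct polar parts of order less than $p$ are inequivalent. Thus, $\alpha$ preserves $B$, and $\alpha(Q_i) = Q_j$ implies $\alpha^* \xi_j = a \xi_i$. Our choices force $\alpha(Q_0) = Q_0$, and in turn, $\alpha = 1$.
\end{proof}

Next, we describe the lifts of a fixed point of conductor two. Let $X_0$ be the $C$-curve $y^p - y = x^2$ over $k$, which has genus $q$. Set
\[
	\Theta \coloneqq \{(a,b,c) \in (\FF_p^\times)^3 : a + b + c = 0\}.
\]
For $\tau = (a,b,c) \in \Theta$, let $F_\tau$ be the $C$-curve over $\Kbar$ given by $v^p = u^{\res{a}}(1-u)^{\res{b}}$ and $\sigma^* v = \zeta v$. It has genus $q$ and exponents $a, b, c$. By Kummer theory, a $C$-cover of $\PP^1_{\Kbar}$ is determined by its branch points and their exponents. Thus, every such cover with three branch points is some $F_\tau$, and $\tau$ is unique up to order. The following is well known, see \cite{ColemanMcCallum}; we include the short proof.

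\begin{lem} \label{lem:reduction}
Each $F_\tau$ has a smooth equivariant model over $\Wbar$ with special fibre $X_0$. Moreover, $R_1$ has a point of type $\{1, -1\}$.
\end{lem}
\begin{proof}
Write $a, b$ for $\res{a}, \res{b}$, and put $u = a/(a+b) + w$. Then
\[
	u^a (1-u)^b = \gamma\,(1 + \epsilon w^2 + w^3 P(w)),
\]
where $P \in \ZZ_p[w]$, and both $\gamma$ and $\epsilon = -(a+b)^3/(2ab)$ are units. Let $\lambda \coloneqq \zeta - 1$, and choose $\rho$ with $\epsilon \rho^2 = \lambda^p$. Substituting $w = \rho x$ and $v = \gamma^{1/p}(1 + \lambda y)$ gives
\[
	\frac{(1 + \lambda y)^p - 1}{\lambda^p} = x^2 + \epsilon^{-1} \rho\, x^3 P(\rho x), \qquad \sigma^* y = \zeta y + 1.
\]
Since $p/\lambda^{p-1}$ reduces to $-1$, this reduces to $y^p - y = x^2$ with $\sigma^* y = y + 1$. Consider the normalisation in $F_\tau$ of the projective $x$-line over a sufficiently large finite extension of $W$. Its special fibre is integral, is birational to $X_0$, and has arithmetic genus $q$. It is therefore smooth.

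In the same way, the curve $v^p = 1 + \lambda^p x$, which has exponents $1$ and $-1$, reduces to $y^p - y = x$.
\end{proof}

\begin{prop} \label{prop:count}
Let $p \ge 5$. The ring $R_2$ is finite over $W$, and every homomorphism $R_2 \to \Wbar$ has type $\{a,b,c\}$ for some $(a,b,c) \in \Theta$. There is a constant $\kappa > 0$ such that the number of homomorphisms of a given type is $\kappa$ times the number of elements of $\Theta$ with that underlying multiset.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:BM}, the universal deformation ring of $(X_0, \sigma)$ is $R_2[\![u_1, \ldots, u_n]\!]$. Each geometric fibre of the universal deformation has a fixed scheme of degree three, and so has a rational quotient by \eqref{eq:RH}. In characteristic $p$, such a curve has a single fixed point, of conductor two. It is thus given by $y^p - y = f(x)$ with $f$ quadratic, and is isomorphic to a base change of $X_0$. A deformation ring is finite over the completed local ring of the coarse space, so the maximal ideal is the only prime of $R_2[\![u_1, \ldots, u_n]\!]$ containing $p$. Therefore, $n = 0$, and $R_2$ is finite over $W$.

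Consequently, homomorphisms $R_2 \to \Wbar$ correspond to isomorphism classes of deformations of $(X_0, \sigma)$ over $\Wbar$. The generic fibre of such a deformation is some $F_\tau$, and its type is the multiset underlying $\tau$.

Fix $\tau$. As $q \ge 2$, the smooth model of $F_\tau$ is unique, and $\Aut(F_\tau, \sigma)$ injects into the automorphism group of the special fibre. By Lemma~\ref{lem:reduction}, that special fibre is isomorphic to $(X_0, \sigma)$. A deformation with generic fibre $F_\tau$ amounts to a choice of such an isomorphism, modulo $\Aut(F_\tau, \sigma)$. There are thus $|\Aut(X_0, \sigma)|/|\Aut(F_\tau, \sigma)|$ of them. Finally, $\Aut(F_\tau, \sigma)/C$ is the group of permutations of the three branch points that preserve exponents, i.e., the stabiliser of $\tau$ in the symmetric group on three letters. We may take $\kappa = |\Aut(X_0, \sigma)|/(6p)$.
\end{proof}

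\section{A character sum} \label{sec:sum}

In view of \eqref{eq:CW2}, the contribution of three fixed points with exponents $\tau = (a_1, a_2, a_3) \in \Theta$ to a Molien term is
\[
	D(\tau) \coloneqq \prod_{j \in \FF_p^\times} (1 - \zeta^j)^{-\nu(j a_1) - \nu(j a_2) - \nu(j a_3)} .
\]
The exponents here are integers because $a_1 + a_2 + a_3 = 0$. Our goal is to sum $D$ over $\Theta$, and the first step is to separate the variables. Let $\chi$ be the Legendre symbol, and define $u \colon \FF_p \to \ZZ[\zeta]$ by $u(0) \coloneqq 0$ and
\[
	u(a) \coloneqq \chi(a) \big(\zeta^{1/(24a)} - \zeta^{25/(24a)}\big) \quad \text{for } a \ne 0.
\]

\begin{lem} \label{lem:factor}
Let $p \ge 5$. There is a nonzero constant $c_p$ such that $D(\tau) = c_p\, u(a_1) u(a_2) u(a_3)$ for all $\tau \in \Theta$.
\end{lem}
\begin{proof}
We write $\doteq$ for equality up to a nonzero factor independent of $\tau$. Set
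\[
	s(j) \coloneqq (\res{j a_1} + \res{j a_2} + \res{j a_3})/p \in \{1, 2\}, \qquad \Phi \coloneqq \{j \in \FF_p^\times : s(j) = 1\}.
\]
Since $s(j) + s(-j) = 3$, the set $\Phi$ contains exactly one element of each pair $\pm j$. The definition of $\nu$ gives
\begin{equation} \label{eq:D}
	D(\tau) \doteq \prod_{i=1}^3 (1 - \zeta^{1/a_i}) \Big/ \prod_{j \in \Phi} (1 - \zeta^j).
\end{equation}
Using $1 - \zeta^j = -\zeta^{j/2}(\zeta^{j/2} - \zeta^{-j/2})$, where the last factor is odd in $j$, we get
\[
	\prod_{j \in \Phi} (1 - \zeta^j) \doteq (-1)^{n}\, \zeta^{m/2}, \qquad n \coloneqq \sum_{j=1}^{q} (s(j) - 1), \quad m \coloneqq \sum_{j \in \Phi} j .
\]

We first determine the sign. Let $n_a$ be the number of $j \in \{1, \ldots, q\}$ with $\res{ja} > q$. Replacing each such $\res{ja}$ by $p - \res{ja}$ turns $\res{a}, \res{2a}, \ldots, \res{qa}$ into a permutation of $1, \ldots, q$. Hence
\[
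	\sum_{j=1}^q \res{ja} \equiv (1 + \cdots + q) + n_a \pmod 2 .
\]
Also, $s(j) \equiv \sum_i \res{j a_i} \pmod 2$, and $(-1)^{n_a} = \chi(a)$ by Gauss's lemma. Thus, $(-1)^n \doteq \chi(a_1 a_2 a_3)$.

To determine $m$, we use a classical congruence for Dedekind sums. For an integer $a$ prime to $p$, set $E(a) \coloneqq \sum_{j=1}^{p-1} j \res{ja}$. Note that $E(1) = p(p-1)(2p-1)/6$. Expanding the congruence $\sum_j (\res{ja} - ja)^2 \equiv 0 \pmod{p^2}$ gives $2a E(a) \equiv (1 + a^2) E(1) \pmod{p^2}$. Hence $p$ divides $E(a)$, and
\[
	E(a)/p \equiv (a + a^{-1})/12 \pmod p .
\]
The indicator function of $\Phi$ is $2 - s$, and $\sum_i a_i = 0$. So, in $\FF_p$,
\[
	m = -\sum_i \frac{E(a_i)}{p} = -\frac{1}{12} \sum_i \frac{1}{a_i}.
\]
Substituting in \eqref{eq:D} yields $D(\tau) \doteq \prod_i \chi(a_i)\, \zeta^{1/(24 a_i)} (1 - \zeta^{1/a_i})$, as desired.
\end{proof}

\begin{prop} \label{prop:vanishing}
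If $p \ge 13$, then $\sum_{\tau \in \Theta} D(\tau) = 0$.
\end{prop}
\begin{proof}
Set $\widehat{u}(t) \coloneqq \sum_a u(a) \zeta^{ta}$. By Lemma~\ref{lem:factor} and orthogonality, the sum in question equals $(c_p/p) \sum_{t \in \FF_p} \widehat{u}(t)^3$.

Let $\mathcal{G} \coloneqq \sum_{a \neq 0} \chi(a) \zeta^a$ be the Gauss sum. For $m \in \FF_p^\times$ and $t \in \FF_p$, Sali\'e's formula \cite[\S12.3]{IwaniecKowalski} reads
\[
	\sum_{a \ne 0} \chi(a)\, \zeta^{m/a + ta} = \chi(m)\, \mathcal{G} \sum_{y^2 = 4mt} \zeta^{y};
\]
it may be checked by taking the Fourier transform in $t$ and completing the square. We apply it with $m = 1/24$ and $m = 25/24$. These differ by the square of $5$, so
\[
	\widehat{u}(t) = \chi(6)\, \mathcal{G} \sum_{y^2 = t/6} (\zeta^{y} - \zeta^{5y}).
\]
This vanishes unless $t = 6y^2$ for some $y \ne 0$. Therefore,
\[
	\sum_{t \in \FF_p} \widehat{u}(t)^3 = \frac{\chi(6)\, \mathcal{G}^3}{2} \sum_{y \in \FF_p} \big(\zeta^{y} + \zeta^{-y} - \zeta^{5y} - \zeta^{-5y}\big)^3 .
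\]
The cube is a linear combination of the characters $y \mapsto \zeta^{ny}$, where $n$ is a sum of three elements of $\{\pm 1, \pm 5\}$. Thus,
\begin{equation} \label{eq:list}
	\pm n \in \{1, 3, 5, 7, 9, 11, 15\}.
\end{equation}
None of these is divisible by a prime $p \ge 13$, so each character sums to zero.
\end{proof}

\begin{rem} \label{rem:thirteen}
For $p = 13$, the function $u$ is odd, and the terms for $\tau$ and $-\tau$ cancel. This reflects Mumford's isomorphism $\det H^0(\omega^2) \cong (\det H^0(\omega))^{13}$ \cite{Mumford}, which makes $\sigma$ act with determinant one on the cotangent space to $\cM_g$. For $p = 7$ and $p = 11$, the corresponding entries of \eqref{eq:list} make the sum nonzero. Thus, the bound in the proposition is sharp.
\end{rem}

\section{The moduli space of curves}

We now combine the previous three sections.

\begin{thm} \label{thm:Mg}
Let $p \ge 13$, and let $X$ be a $C$-curve over $k$ of genus $g \ge 3$. Suppose that $X$ has a fixed point of conductor two, and that $C$ is its own normaliser in $\Aut(X)$. Then $M_g \otimes \FF_p$ is not normal at the point defined by $X$, and $\varphi_p$ is not an isomorphism there.
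\end{thm}
\begin{proof}
Let $S$ be the universal deformation ring of $X$. By Lemmas~\ref{lem:criterion} and~\ref{lem:sylow}, it suffices to show that $H^1(C, S) \ne 0$.

Let $P_0$ be a fixed point of conductor two, and let $\Sigma$ be the set of $W$-homomorphisms $R_2 \to \Wbar$. By Proposition~\ref{prop:count}, $\Sigma$ is finite. Choose $V$ as in Section~\ref{sec:molien}, large enough to contain the images of all $s \in \Sigma$, and replace $S$ by $S \otimes_W V$. Since $R_2$ is finite over $W$, Theorem~\ref{thm:BM} gives
\[
	S/I \cong R_2 \otimes_W R',
\]
where $R'$ is a complete local $V$-algebra. The local deformation at $P_0$ comes from $R_2$, and those at the other fixed points come from $R'$.

Each $s \in \Sigma$ gives a surjection $S/I \to R'$. A prime of $S/I$ not containing $p$ contains the kernel of exactly one of these, since $(R_2 \otimes_W V)[1/p]$ is artinian with all residue fields equal to $V[1/p]$. The horizontal primes $\fz$ thus correspond to the pairs $(s, \fz')$, where $s \in \Sigma$ and $\fz'$ is a minimal prime of $R'$ not containing $p$. Under this correspondence, $S/\fz \cong R'/\fz'$.

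On the other hand, $R_2/pR_2$ is artinian local with residue field $k$. So the primes of $S/I$ containing $p$ correspond to those of $R'$ containing $p$, by a bijection that does not depend on $s$. Fix a minimal prime $\fp$ of $(I, p)$, and let $\fp'$ be the corresponding prime of $R'$. The prime $\fz = (s, \fz')$ lies in $\fp$ if and only if $\fz' \subset \fp'$. In that case,
\[
	e(\fz) = \ell\big(R'_{\fp'}/(\fz', p)\big) \eqqcolon e(\fz')
\]
is independent of $s$.

For each $\fz'$, choose a local $V$-homomorphism $y' \colon R'/\fz' \to \Wbar$. We compute $\mu(s, \fz')$ at the point $(s, y')$, using Remark~\ref{rem:KS}. The resulting $C$-curve has a quotient of the same genus as $X/C$, by \eqref{eq:RH}. Its three fixed points specialising to $P_0$ have exponents given by the type $\tau_s$ of $s$, and its remaining exponents depend only on $y'$. By \eqref{eq:CW2},
\[
	\mu(s, \fz') = D(\tau_s)\, D'(\fz')
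\]
for some $D'(\fz') \in \QQ(\zeta)$ that is independent of $s$. Propositions~\ref{prop:count} and~\ref{prop:vanishing} now give
\[
	\sum_{\fz \subset \fp} e(\fz)\, \mu(\fz)
	= \Big(\sum_{s \in \Sigma} D(\tau_s)\Big) \Big(\sum_{\fz' \subset \fp'} e(\fz') D'(\fz')\Big)
	= \kappa \Big(\sum_{\tau \in \Theta} D(\tau)\Big) \Big(\sum_{\fz' \subset \fp'} e(\fz') D'(\fz')\Big) = 0.
\]
Applying $\T$, we conclude from Corollary~\ref{cor:obstruction} that $H^1(C, S) \ne 0$.
\end{proof}

\begin{cor} \label{cor:Mg}
Let $p \ge 13$, and suppose that
\[
	g = ph + e\,(p-1)/2, \qquad h \ge 0, \quad e \ge 1, \quad e \ne 2, \quad (h,e) \ne (0,1).
\]
Then $M_g \otimes \FF_p$ is not normal, and $\varphi_p$ is not an isomorphism. In particular:
\begin{enumerate}[label=(\arabic*)]
	\item this holds whenever $g \ge p(p-1)/2$;
	\item for every $g \ge 54$, it holds for some $p \in \{13, 17, 23\}$;
	\item for $(g,p) = (18, 13)$, the curve $y^{13} - y = x^2 + x + 1/x$ defines a non-normal point.
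\end{enumerate}
\end{cor}
\begin{proof}
The curves of Lemma~\ref{lem:existence} realise $d = \sum_i (m_i + 1) = 3$ for every $h \ge 1$, and every $d \ge 5$ for every $h \ge 0$. By \eqref{eq:RH}, they have the stated genera, with $e = d - 2$. Theorem~\ref{thm:Mg} applies to them.

For (1), choose $0 \le h < q$ with $h \equiv g \pmod q$. As $p \equiv 1 \pmod q$, the number $e = (g - ph)/q$ is an integer, and $e \ge p/q > 2$.

For (2), the prime $13$ covers all $g \ge 78$ by (1). The same choice of $h$ shows that it covers all $54 \le g \le 77$ other than $59$, $64$, $65$, and $77$. For these, take $(p, h, e)$ to be $(17, 3, 1)$, $(17, 0, 8)$, $(17, 1, 6)$, and $(23, 0, 7)$, respectively.

For (3), the curve has genus $18$, with conductors two and one. An automorphism normalising $C$ induces a map $x \mapsto \alpha x$ with $\alpha^2 = \alpha$, and so lies in $C$.
\end{proof}

Since $M_g$ is open in the coarse moduli space of stable curves, the same conclusions hold for the latter.

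\section{The moduli space of abelian varieties}

Lastly, we show that Theorem~\ref{thm:ordinary} does not extend beyond the ordinary locus. In characteristic three, it is enough to know the signs of the Molien terms.

\begin{thm} \label{thm:Ag}
If $g = 5$ or $g \ge 7$, then $A_g \otimes \FF_3$ is not normal, and $\varphi_3$ is not an isomorphism.
\end{thm}
\begin{proof}
Let $p = 3$, and write $g = 3h + d - 2$ with $h \ge 0$ and $d \in \{7, 9, 11\}$. Lemma~\ref{lem:existence} gives a $C$-curve $X$ of genus $g$ with one fixed point of conductor two and $(d-3)/2$ of conductor one, such that $C$ is its own normaliser. In particular, $X$ is not hyperelliptic, as the hyperelliptic involution is central. By Torelli's theorem \cite[Appendix]{Lauter}, its polarised Jacobian $(J, \theta)$ has automorphism group $\Aut(X) \times \{\pm 1\}$. Let $S$ be the universal deformation ring of $(J, \theta)$, with scalars extended to $V = W[\zeta]$. By Lemmas~\ref{lem:criterion} and~\ref{lem:sylow}, it suffices to show that $H^1(C, S) \ne 0$.

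Let $\fz$ be a horizontal prime, and $A_y$ an abelian variety as in Remark~\ref{rem:KS}. For $\ell \ne 3$, the $\ell$-adic Tate modules of $A_y$ and $J$ are isomorphic representations of $C$. Hence the multiplicities of $1, \zeta, \zeta^2$ on $H^0(A_y, \Omega^1)$ are $h, \alpha, \beta$, where $\alpha + \beta = g - h = 2h + d - 2$ is odd. Passing to the symmetric square, we get
\[
	\dim S/\fz = 1 + \binom{h+1}{2} + \alpha\beta,
\]
and the multiplicities of $\zeta$ and $\zeta^2$ on $N_\fz$ are
\[
	n_1 = h\alpha + \binom{\beta+1}{2} \quad\text{and}\quad n_2 = h\beta + \binom{\alpha+1}{2}.
\]
Thus, $n_1 - n_2 = (\alpha - \beta)(1 - d)/2$. Identifying $\zeta$ with $e^{2\pi i/3}$, we have $1 - \zeta = \sqrt{3}\, e^{-\pi i/6}$, and so
\[
	\T(\mu(\fz)) = 2 \cdot 3^{-(n_1 + n_2)/2} \cos \frac{\pi (\alpha - \beta)(d-1)}{12}.
\]
As $d \in \{7, 9, 11\}$, this is at most zero whenever $|\alpha - \beta| = 1$.

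By Theorem~\ref{thm:BM} and Lemma~\ref{lem:reduction}, the pair $(X, \sigma)$ has a lift to $\Wbar$ with type $\{1,1,1\}$ at the point of conductor two, and type $\{1,-1\}$ at the others. By \eqref{eq:CW1}, its Jacobian satisfies $|\alpha - \beta| = 1$. Hence some horizontal prime $\fz_0$ has $|\alpha - \beta| = 1$.

Choose a minimal prime $\fp$ of $(I, p)$ for which $\dim S/\fp$ is as large as possible; then $\dim S/\fp \ge \dim S/\fz_0 - 1$. Every horizontal $\fz \subset \fp$ satisfies $\dim S/\fz \ge \dim S/\fp + 1 \ge \dim S/\fz_0$. Since $\alpha + \beta$ is a fixed odd number, the product $\alpha\beta$ is maximal only when $|\alpha - \beta| = 1$. Therefore, $\T(\mu(\fz)) \le 0$ for all such $\fz$, and Corollary~\ref{cor:obstruction} completes the proof.
\end{proof}

\end{document}
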